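# A short proof of piecewise Schauder estimates for elliptic systems with touching interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a divergence-form elliptic system whose coefficients and data are piecewise $C^{m,\gamma}$, with $C^{m+1,\gamma}$ interfaces that may touch. Kim proved for $\gamma\le 1/4$ that solutions are piecewise $C^{m+1,\gamma}$, uniformly in the distances between the interfaces. We give a short proof by induction on $m$. An ordinary partial derivative of the solution, with its jumps subtracted, solves a system of the same kind, and the jumps are small enough to be absorbed. We also prove the case $m=0$ directly. The argument is self-contained and works for every $\gamma\in(0,1)$.

## 1. Introduction

### 1.1 The theorem

Write $x=(x',t)\in\mathbb R^{n-1}\times\mathbb R$, $Q_r(z)=z+(-r,r)^n$, $Q_r=Q_r(0)$ and $Q_r'=(-r,r)^{n-1}$. Fix $\gamma\in(0,1)$ and an integer $m\ge0$. Functions $\varphi_1\le\dots\le\varphi_L$ on $Q_R'$ cut $Q_R$ into the open *layers*
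$$\Omega_k=\{x\in Q_R:\varphi_k(x')<t<\varphi_{k+1}(x')\},\qquad 0\le k\le L,$$
where $\varphi_0=-\infty$ and $\varphi_{L+1}=+\infty$. The graphs may touch on any set, so a layer may have cusps, be disconnected, or be empty. For open $U$ put
$$|f|_{m;U}=\sum_{|\alpha|\le m}\Big(\sup_U|D^\alpha f|+\sup_{x\ne y\in U}\frac{|D^\alpha f(x)-D^\alpha f(y)|}{|x-y|^\gamma}\Big),\qquad \|f\|_{m;U}=\sum_{k}|f|_{m;U\cap\Omega_k}.$$
We write $f\in X^m(U)$ if for each $k$ there is $f_k\in C^{m,\gamma}_{\rm loc}(U)$ with $f=f_k$ on $U\cap\Omega_k$. By a partition of unity, this is a local property. The norm $\|f\|_{m;U}$ does not involve the extensions $f_k$.

We study the system
$$\operatorname{div}(A\,Du)=\operatorname{div}F\quad\text{in }Q_R. \tag{1.1}$$
Here $u$ takes values in $\mathbb R^N$, $F$ takes values in $\mathbb R^{N\times n}$, and $A(x)$ is a linear map of $\mathbb R^{N\times n}$. We assume that $A=A_k$ on $\Omega_k$ and that
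$$|D\varphi_k|_{m;Q_R'}\le M,\qquad |A_k|_{m;Q_R}\le M,\qquad A_k(x)\xi:\xi\ge\lambda|\xi|^2 \tag{1.2}$$
for all $x\in Q_R$ and $\xi\in\mathbb R^{N\times n}$, where $\lambda>0$.

**Theorem 1.** *Assume (1.2), and let $F\in X^m(Q_R)$ with $\|F\|_{m;Q_R}<\infty$. If $u\in H^1(Q_R)$ is a weak solution of (1.1), then $Du\in X^m(Q_R)$, and for $0<\rho<R$,*
$$\|Du\|_{m;Q_\rho}\le C\big(\|u\|_{L^2(Q_R)}+\|F\|_{m;Q_R}\big). \tag{1.3}$$
*The constant depends only on $n,N,m,\gamma,L,\lambda,M,\rho,R$.*

This contains the main theorem of Kim [10, Theorem 1.8]. There $R=7$, $\gamma\le1/4$, the slopes are at most $1/(20n)$, and $E=\|u\|_{m;Q_7}+\|F\|_{m;Q_7}$ is assumed finite. Taking $\rho=5$ in (1.3) gives
$$\|D^{m+1}u\|_{L^\infty(Q_5\cap\Omega_k)}+[D^{m+1}u]_{C^\gamma(Q_5\cap\Omega_k)}\le CE .$$
Kim's three inequalities bound the mean square, the squared supremum and the squared Hölder seminorm of $D^{m+1}u$ on $Q_r(z)\cap\Omega_k$, where $Q_{2r}(z)\subset Q_5$. Their right sides are at least $cr^{-2}E^2$, $cE^2$ and $cr^{-2\gamma}E^2$, respectively. Since $r\le5/2$, all three follow.

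As in [10, (1.8) and (3.3)], we take the pieces of $A$ and $F$ to be restrictions of $C^{m,\gamma}$ functions. The appendix shows that (1.3) also holds without this convention on $F$.

### 1.2 Previous results

*The case $m=0$.* For $C^{1,\mu}$ interfaces, piecewise $C^{1,\gamma}$ estimates independent of the distances between interfaces are due to Li and Vogelius [13] for equations. Li and Nirenberg [12] proved them for systems, with $\gamma\le\mu/(2+2\mu)$. Dong and Xu [7] reached $\gamma\le\mu/(1+\mu)$; see also Kim and Shin [11]. For planar scalar equations with piecewise constant coefficients, Ammari, Bonnetier, Triki and Vogelius [1] obtained every $\gamma<\mu$.

*The case $m\ge1$.* This was posed as an open problem in [12, 13]. I know of two general proofs, both from 2022. One is Kim's [10]. The other is by Dong and Xu [8], who also treat parabolic systems, which we do not consider. They assume $C^{m+1,\mu}$ interfaces and piecewise $C^{m,\delta}$ coefficients and data with $\delta>1/2$, and they obtain the exponent $\min\{\mu,1/2\}$. Stokes systems are treated in [6].

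Both proofs differentiate $m$ times along vector fields tangent to all the interfaces. The derivatives of these fields blow up where the interfaces approach each other. Both proofs therefore need corrections depending on a base point, estimates of singular terms, and a new Campanato iteration at order $m+1$. Both also quote a gradient estimate from earlier work.

### 1.3 What is new

1. **Order $m$ follows from order $m-1$ by one differentiation** (Section 3). We use the constant fields $\partial_1,\dots,\partial_{n-1}$. After zooming in, they are almost tangent to the interfaces. The jumps they create therefore carry a small factor and can be absorbed. The step consists of identity (3.6) and the product estimate (3.7). It involves no singular terms and no Campanato iteration.

2. **There is no loss of exponent.** Theorem 1 holds for all $m\ge0$ and $\gamma\in(0,1)$, with the same $\gamma$ for the interfaces, the data and the solution. To my knowledge this is new even for $m=0$.

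For $m\ge1$ and $\gamma\le1/4$, the induction could start from the known gradient estimates, as the earlier proofs do. Section 4 proves the base case instead, which makes the paper self-contained and gives the full range of $\gamma$.

Several ingredients are borrowed. That nearby interfaces are almost parallel, and the resulting comparison with laminates, come from [12, 13]. The regularity of laminates goes back to [3]. Heaviside corrections appear in [10], and flux jumps are converted into divergence-form data in [5, 8]. Campanato's method is applied to a continuous substitute for $Du$ in [4, 7, 11]. The compactness argument in Lemma 5 is in the style of [2].

### 1.4 Standard tools

We use the Lax–Milgram lemma, Caccioppoli's inequality, the Sobolev and Rellich theorems, and Campanato's characterization of Hölder spaces [9, Theorem 2.9]. We also use Whitney's extension theorem [14, Chapter VI, §2] in the following form.

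**(Ext)** *Suppose any $x,y\in U$ are joined in $U$ by a path of length at most $3|x-y|$. Then every $f$ with $|f|_{m;U}<\infty$ has an extension with $|f|_{m;\mathbb R^n}\le C|f|_{m;U}$, where $C$ is independent of $U$. For $m=0$ no condition on $U$ is needed.*

The compatibility conditions in Whitney's theorem follow here from Taylor's formula along the paths.

## 2. Zooming in

Call the problem *$\varepsilon$-flat* if $R=5$ and $|D\varphi_k|_{m;Q_5'}\le\varepsilon\le 1$ for all $k$.

**Lemma 2.** *Let $z\in Q_\rho$ and $\kappa=5(1+nM)$. For small $r>0$ there is an affine map $\Phi$ with $\Phi(0)=z$,*
$$Q_{r/\kappa}(z)\subset\Phi(Q_1),\qquad \Phi(Q_5)\subset Q_{\kappa r}(z),$$
*such that $r^{-1}u\circ\Phi$ solves a $Cr^{\gamma/2}$-flat problem. The constant $C$, the new values of $\lambda$ and $M$, and the threshold for $r$ depend only on the parameters in Theorem 1.*

*Proof.* Discard the graphs that miss $Q_{\kappa r}(z)$. If $h\ge0$ is the difference of two remaining functions $\varphi_k$, then $h(z')\le Cr$. Moving a distance $\sqrt r$ from $z'$ in the direction $-Dh(z')$ gives
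$$0\le h(z')-r^{1/2}|Dh(z')|+2Mr^{(1+\gamma)/2}.$$
Hence $|Dh(z')|\le Cr^{\gamma/2}$.

Let $p$ be the gradient at $z'$ of one remaining $\varphi_k$, or $p=0$ if none remains. Put $\Phi(y)=z+r(y',y_n+p\cdot y')$. The new graphs have gradients $D\varphi_k(z'+ry')-p$, whose norms are at most $Cr^{\gamma/2}$. The dilation does not worsen (1.2), and the shear changes $\lambda$ and $M$ by bounded factors. ∎

For points at distance at least $d$, a Hölder quotient is controlled by the supremum. Thus
$$\|f\|_{m;Q_\rho}\le C_d\sup_{z\in Q_\rho}\|f\|_{m;Q_d(z)}. \tag{2.1}$$
By Lemma 2 and (2.1), **it suffices to prove (1.3) for $\varepsilon$-flat problems with $\rho=1$**, where we may choose $\varepsilon$ depending on $n,N,m,\gamma,L,\lambda,M$. In each argument below, constants $C$ are independent of $\varepsilon$ until $\varepsilon$ is fixed.

We will use the notation
$$H_k=\mathbf 1_{\{t>\varphi_k(x')\}},\qquad \nu_k(x')=(-D\varphi_k(x'),1),\qquad \langle\delta_k,\psi\rangle=\int\psi(x',\varphi_k(x'))\,dx'.$$
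In the sense of distributions, $DH_k=\nu_k\delta_k$.

## 3. The induction step

Let $m\ge1$, and assume Theorem 1 for $m-1$. Braces denote derivatives taken inside the layers. Thus $\{\partial_if\}$ is a function, whereas $\partial_if$ is a distribution.

Inside a layer, (1.1) can be solved for $\partial_t^2u$, because its coefficient matrix is invertible by ellipticity. Consequently
$$\|Du\|_{m;U}\le C\Big(\sum_{\ell<n}\|\{D\partial_\ell u\}\|_{m-1;U}+\|Du\|_{m-1;U}+\|F\|_{m;U}\Big) \tag{3.1}$$
whenever the right side is finite.

In §§3.1–3.2 we prove (1.3) for an $\varepsilon$-flat problem, assuming that $Du\in X^m(Q_5)$. In §3.3 we show that this assumption always holds.

### 3.1 Differentiating the system

On $Q_3'$, each $|\varphi_k|$ ranges over an interval of length at most $6n\varepsilon$. Require $6nL\varepsilon<1$, and choose $\tau\in(2,3)$ outside these intervals. Work in $Q=Q_\tau$ and discard the graphs that miss it. The others satisfy $|\varphi_k|<\tau$ on $Q'=Q'_\tau$.

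Ordered $C^1$ graphs are tangent wherever they meet. So the $\nu_k$ define a single vector field $\nu=(\nu^1,\dots,\nu^{n-1},1)$ on the union of the graphs. For $f\in X^m(Q)$, fix extensions $f_k$ and define the jumps and the jump measure by
$$[f]_k(x')=(f_k-f_{k-1})(x',\varphi_k(x')),\qquad Jf=\sum_{k\ge1}[f]_k\,\delta_k .$$
Differentiating $f=f_0+\sum_{k\ge1}(f_k-f_{k-1})H_k$ gives
$$\partial_if=\{\partial_if\}+\nu^iJf. \tag{3.2}$$

Fix $\ell<n$ and put $\sigma=A\,Du-F$. The singular parts of the identities $\partial_t\partial_\ell u=\partial_\ell\partial_tu$ and $\operatorname{div}\sigma=0$ are the transmission conditions
$$J\partial_\ell u=\nu^\ell J\partial_tu,\qquad (J\sigma)\nu=0. \tag{3.3}$$

Now define
$$Kf=\sum_{k\ge1}\partial_\ell\varphi_k(x')\,[f]_k(x')\,H_k\ \in X^m(Q).$$
This function is independent of $t$ in each layer. Its definition and (3.2) give
$$JKf=-\nu^\ell Jf,\qquad \{\partial_\ell f\}=\partial_\ell f+\partial_tKf. \tag{3.4}$$

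**Lemma 3.** *The function*
$$w=\partial_\ell u+K\partial_tu \tag{3.5}$$
*belongs to $H^1(Q)$ and solves $\operatorname{div}(A\,Dw)=\operatorname{div}G$, where*
$$G=\{\partial_\ell F\}-\{\partial_\ell A\}Du+A\{DK\partial_tu\}+\{\operatorname{div}K\sigma\}\otimes e_n\ \in X^{m-1}(Q). \tag{3.6}$$

*Proof.* By (3.3) and (3.4), $Jw=0$. Hence $Dw=\{Dw\}$ is bounded and $w\in H^1(Q)$.

Likewise $(JK\sigma)\nu=-\nu^\ell(J\sigma)\nu=0$, so $\operatorname{div}K\sigma=\{\operatorname{div}K\sigma\}$. Using (3.4) again,
$$\operatorname{div}\{\partial_\ell\sigma\}=\partial_\ell\operatorname{div}\sigma+\partial_t\operatorname{div}K\sigma=\operatorname{div}\big(\{\operatorname{div}K\sigma\}\otimes e_n\big).$$
It remains to substitute
$$\{\partial_\ell\sigma\}=A\,Dw-A\{DK\partial_tu\}+\{\partial_\ell A\}Du-\{\partial_\ell F\}.\qquad∎$$

The last two terms of (3.6) are of top order. They are small because of the factor $\partial_\ell\varphi_k$ in $K$.

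**Lemma 4.** *For $f\in X^m(Q)$,*
$$\|Kf\|_{m;Q}\le C\varepsilon\|f\|_{m;Q}. \tag{3.7}$$

*Proof.* If the graphs are disjoint, this is just the chain and product rules. In general we group the terms by layer. Let $U_k\subset Q'$ be the projection of $\Omega_k\cap Q$, so $U_0=U_L=Q'$. Put $a_0=0$ and
$$a_k=\partial_\ell\varphi_k\,f_k(\cdot,\varphi_k)\quad(k\ge1),\qquad b_k=\partial_\ell\varphi_{k+1}\,f_k(\cdot,\varphi_{k+1})\quad(k<L).$$
Over $U_k$, these expressions evaluate $f_k$ in the closure of $\Omega_k\cap Q$. So the chain and product rules bound $|a_k|_{m;U_k}$ and $|b_k|_{m;U_k}$ by $C\varepsilon\|f\|_{m;Q}$. On $\Omega_j\cap Q$ we have
$$Kf=a_j+\sum_{k<j}(a_k-b_k).$$
It is therefore enough to show that $g=a_k-b_k$ satisfies $|g|_{m;Q'}=|g|_{m;U_k}$.

The function $g$ lies in $C^m(Q')$. It vanishes off $U_k$, where the two graphs are tangent. Hence its derivatives up to order $m$ vanish outside $\overline{U_k}$ and on the relative boundary of $\overline{U_k}$ in $Q'$. Every segment from $\overline{U_k}$ to its complement meets this boundary, which proves the equality. ∎

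### 3.2 Absorption

Apply Theorem 1, at order $m-1$, to $w$ on the cubes $Q_1\subset Q_2$. By (3.5)–(3.7),
$$\|Dw\|_{m-1;Q_1}\le C\big(\|w\|_{L^2(Q_2)}+\|G\|_{m-1;Q_2}\big)\le C\varepsilon\|Du\|_{m;Q_3}+C\big(\|Du\|_{m-1;Q_3}+\|F\|_{m;Q_3}\big).$$
The same bound holds for $\{D\partial_\ell u\}=Dw-\{DK\partial_tu\}$. So (3.1) gives
$$\|Du\|_{m;Q_1}\le C\varepsilon\|Du\|_{m;Q_3}+C\big(\|Du\|_{m-1;Q_3}+\|F\|_{m;Q_3}\big). \tag{3.8}$$

We absorb the first term by the usual scaling argument. Let
$$Y=\sup\big\{\|(Du)(z+r\,\cdot)\|_{m;Q_1}:\ Q_{4r}(z)\subset Q_4\big\},$$
where each norm refers to the rescaled layers. Since $r\le1$, we have $Y\le\|Du\|_{m;Q_4}<\infty$. If $(z,r)$ is admissible in this supremum, then so is $(y,r/4)$ for every $y\in Q_{3r}(z)$. By (2.1), therefore, $\|(Du)(z+r\,\cdot)\|_{m;Q_3}\le CY$.

Estimate (3.8) used the system only in $Q_3$, and rescaling preserves (1.2) and the bound $\varepsilon$ on the graphs. Applying it to each $r^{-1}u(z+r\,\cdot)$ yields
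$$Y\le C\varepsilon Y+C\big(\|Du\|_{m-1;Q_4}+\|F\|_{m;Q_4}\big).$$
Fix $\varepsilon$ with $C\varepsilon\le1/2$, and bound $\|Du\|_{m-1;Q_4}$ by the induction hypothesis. Since $\|Du\|_{m;Q_1}\le Y$, this proves (1.3).

### 3.3 Removing the regularity assumption

We show, under the hypotheses of Theorem 1, that $Du\in X^m$ near each point $z$.

**(a) At most one graph passes through $z$.** This case is classical. Flatten the graph, if there is one, by $(x',t)\mapsto(x',t-\varphi_k(x'))$. The coefficients and data remain piecewise $C^{m,\gamma}$.

Let $\Delta_s$ be the difference quotient in a direction $e_\ell$ with $\ell<n$. Then $\Delta_su$ is locally bounded in $L^2$ and solves the system with data
$$\Delta_sF-(\Delta_sA)\,Du(\cdot+se_\ell).$$
By the induction hypothesis these data are locally bounded in $\|\cdot\|_{m-1}$ as $s\to0$, and hence so is $D\Delta_su$. Letting $s\to0$ and using (3.1), we find that $\|Du\|_m$ is finite near $z$. Now (Ext), applied on half-cubes, gives $Du\in X^m$ near $z$.

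**(b) The general case.** Apply Lemma 2 with $r$ so small that only the graphs through $z$ remain. We may then assume that the problem is $\varepsilon$-flat with $\varepsilon$ as in §3.2, that $\varphi_k(0)=0$, and that $|F_k|_{m;Q_5}<\infty$.

For small $s>0$, the graphs $\varphi_k+ks$ are disjoint. Let $\Omega_k^s$ be their layers, and put $A^s=A_k$ and $F^s=F_k$ on $\Omega_k^s$. Let $u^s\in u+H_0^1(Q_5)$ solve the corresponding system. By dominated convergence,
$$\lambda\|Du^s-Du\|_{L^2}\le\|(A-A^s)Du+F^s-F\|_{L^2}\to0\qquad(s\to0).$$
By (a), $Du^s\in X^m(Q_5)$. So §3.2 bounds $\|Du^s\|_{m;Q_1}$ uniformly in $s$.

Each $\Omega_k^s\cap Q_1$ has the form $\{x'\in Q_1',\ a(x')<t<b(x')\}$, where $a<b$ are 1-Lipschitz. To join two of its points $x,y$, move over the segment $[x',y']$ keeping $(t-a)/(b-a)$ fixed, and then move vertically. This path has length at most $3|x-y|$.

By (Ext), the restrictions of $Du^s$ to $\Omega_k^s\cap Q_1$ thus have extensions bounded in $C^{m,\gamma}(\mathbb R^n)$. A subsequence converges locally uniformly to a $C^{m,\gamma}$ function, which equals $Du$ on $\Omega_k\cap Q_1$. Hence $Du\in X^m(Q_1)$.

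This completes the induction step.

## 4. The case $m=0$

By (Ext), only the estimate (1.3) needs proof. Consider an $\varepsilon$-flat problem with $\|u\|_{L^2(Q_5)}+\|F\|_{0;Q_5}\le1$. By (Ext) again, we may choose the extensions so that $|F_k|_{0;Q_5}\le C$.

For $z\in Q_2$ and $r\le1$ write
$$\langle f\rangle_r=\Big(\frac1{|Q_r|}\int_{Q_r(z)}|f|^2\Big)^{1/2},\qquad \operatorname{osc}_rf=\min_{b\text{ constant}}\langle f-b\rangle_r .$$
For $\xi\in\mathbb R^{N\times n}$, let $\xi'$ denote its first $n-1$ columns. Put
$$B_k(x)\xi=\big(\xi',(A_k(x)\xi)e_n\big),\qquad B=B_k\text{ on }\Omega_k .$$
By ellipticity, $B_k(x)$ is invertible with bounded inverse.

### 4.1 Comparison with a laminate

**Lemma 5.** *There is $C_0$ such that for each $\theta\in(0,1/2)$ there is $\eta\in(0,1)$ with the following property. If $\varepsilon,r\le\eta$ and $w\in H^1(Q_r(z))$ solves $\operatorname{div}(A\,Dw)=\operatorname{div}G$ with $G\in L^2$, then*
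$$\operatorname{osc}_{\theta r}(B\,Dw)\le C_0\theta\langle Dw\rangle_r+\eta^{-1}\langle G\rangle_r .$$

*Proof.* Rescale $Q_r(z)$ to $Q_1$. First suppose that $A=A(t)$ and $G=0$, and put $V=B\,Dw$. By difference quotients and Caccioppoli's inequality, every $x'$-derivative of $V$, of any order, is bounded in $L^2(Q_{1/2})$ by a constant times $\langle Dw\rangle_1$. The system, together with $\partial_t\partial_\ell w=\partial_\ell\partial_tw$ and $Dw=B^{-1}V$, gives
$$\partial_tV=\sum_{\ell<n}E_\ell(t)\,\partial_\ell V$$
with bounded linear maps $E_\ell(t)$. So $V\in H^1\big((-\tfrac12,\tfrac12);H^j(Q_{1/2}')\big)$ for every $j$. Sobolev's theorem bounds $D_{x'}V$ in $L^\infty$, and the identity then bounds $\partial_tV$. Thus
$$\operatorname{osc}_\theta V\le C_1\theta\langle Dw\rangle_1. \tag{4.1}$$

Take $C_0=2C_1$, and suppose the lemma fails for some $\theta$ and every $\eta=1/i$. After rescaling, we obtain $A^i,B^i,G^i$ and $w^i$ of mean zero with
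$$\langle Dw^i\rangle_1=1,\qquad \operatorname{osc}_\theta(B^iDw^i)>C_0\theta+i\langle G^i\rangle_1 .$$
The oscillations are bounded, so $G^i\to0$ in $L^2$. Along a subsequence, each graph converges uniformly to a constant in $[-\infty,\infty]$, and each $A_k^i$ converges uniformly to a constant. Hence $A^i\to\bar A(t)$ almost everywhere. We may also assume that $w^i\to w$ weakly in $H^1$ and strongly in $L^2$.

Then $\operatorname{div}(\bar A\,Dw)=0$ and $\langle Dw\rangle_1\le1$. Caccioppoli's inequality for
$$\operatorname{div}\big(A^iD(w^i-w)\big)=\operatorname{div}\big(G^i+(\bar A-A^i)Dw\big)$$
shows that $Dw^i\to Dw$ in $L^2(Q_{1/2})$. So $\operatorname{osc}_\theta(\bar B\,Dw)\ge2C_1\theta$, contradicting (4.1). ∎

### 4.2 Transporting the gradient to the bottom layer

Given $x\in Q_5$ and a matrix $\xi_0$, define $\xi_1,\dots,\xi_L$ and $c_1,\dots,c_L\in\mathbb R^N$ by the algebraic transmission conditions
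$$\xi_k-\xi_{k-1}=c_k\otimes\nu_k(x'),\qquad(\sigma_k-\sigma_{k-1})\,\nu_k(x')=0,\qquad\text{where }\sigma_k=A_k(x)\xi_k-F_k(x). \tag{4.2}$$
The maps $c\mapsto\big(A_j(c\otimes\nu_k)\big)\nu_k$ are uniformly coercive. So (4.2) determines $\xi_k$ from $\xi_{k-1}$, and conversely.

Thus $\xi_k=T_k(x)\xi_0$ for an invertible affine map $T_k(x)$. The coefficients of $T_k$ and $T_k^{-1}$ are bounded in $C^\gamma(Q_5)$ by $C$. The linear part $S_k$ of $T_k$ is obtained by setting all $F_j=0$ in (4.2). Since $|\nu_k-e_n|\le\varepsilon$, conditions (4.2) then give $|B_k\xi_k-B_{k-1}\xi_{k-1}|\le C\varepsilon|\xi_0|$. Therefore
$$|B_kS_k-B_0|\le C\varepsilon. \tag{4.3}$$

Define
$$W(x)=T_k(x)^{-1}Du(x)\qquad(x\in\Omega_k).$$
We will show that $|W|_{0;Q_1}\le C$, so that $W$ is Hölder continuous across the interfaces. This proves (1.3), because $Du=T_kW$ on $\Omega_k$.

### 4.3 Decay of the oscillation of $W$

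Fix $z\in Q_2$ and $r\le\varepsilon$. Let $b$ be the mean of $W$ on $Q_r(z)$, and put $\beta=r^\gamma(1+|b|)$. Let $\xi_k,c_k,\sigma_k$ be the constants given by (4.2) with $x=z$ and $\xi_0=b$. They are all $O(1+|b|)$. With $\zeta_k=\sigma_k-\sigma_{k-1}$, put
$$P=bx+\sum_{k\ge1}c_k\big(t-\varphi_k(x')\big)_+,\qquad \Theta=\sigma_0+\sum_{k\ge1}\big(\zeta_k-(\zeta_k\nu_k(x'))\otimes e_n\big)H_k .$$
These functions follow the true interfaces, which is why no exponent is lost. We have $\operatorname{div}\Theta=0$, since
$$\operatorname{div}(\zeta_kH_k)=\zeta_k\nu_k\,\delta_k=\partial_t(\zeta_k\nu_kH_k).$$
Also $|\nu_k(x')-\nu_k(z')|\le Cr^\gamma$ in $Q_r(z)$, and $\zeta_k\nu_k(z')=0$. Hence
$$DP=\xi_j+O(\beta),\qquad\Theta=\sigma_j+O(\beta)\qquad\text{on }\Omega_j\cap Q_r(z).$$

It follows that $w=u-P$ solves $\operatorname{div}(A\,Dw)=\operatorname{div}G$ in $Q_r(z)$, with
$$G=F-A\,DP+\Theta=O(\beta).$$
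On $\Omega_j\cap Q_r(z)$,
$$Dw=T_j(x)W-T_j(z)b+O(\beta)=S_j(x)(W-b)+O(\beta).$$
By (4.3) and $r\le\varepsilon$, this gives
$$B\,Dw=B_0(z)(W-b)+O\big(\varepsilon^\gamma|W-b|+\beta\big).$$
The map $B_0(z)$ is constant and has bounded inverse. So, if $\varepsilon\le\eta$, Lemma 5 yields
$$\operatorname{osc}_{\theta r}W\le C\big(\theta+\varepsilon^\gamma\theta^{-n/2}\big)\operatorname{osc}_rW+C\eta^{-1}r^\gamma(1+|b|).$$
Since $\gamma<1$, we can fix first $\theta$ and then $\varepsilon\le\eta$ so that the coefficient of $\operatorname{osc}_rW$ is at most $\theta^\gamma/2$.

Let $r_i=\theta^i\varepsilon$ and $a_i=r_i^{-\gamma}\operatorname{osc}_{r_i}W$, and let $b_i$ be the mean of $W$ on $Q_{r_i}(z)$. Then
$$a_{i+1}\le\tfrac12a_i+C_2(1+|b_i|),\qquad|b_{i+1}|\le|b_i|+\theta^{-n/2}r_i^\gamma a_i .$$
So $y_i=\max\{a_i,\,2C_2(1+|b_i|)\}$ satisfies $y_{i+1}\le(1+Cr_i^\gamma)y_i$. Caccioppoli's inequality gives $\|W\|_{L^2(Q_3)}\le C$, and hence $y_0\le C$. Since $\sum r_i^\gamma<\infty$, all $y_i$ are at most $C$.

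Thus $\operatorname{osc}_rW\le Cr^\gamma$ for all $z\in Q_2$ and $r\le\varepsilon$. Campanato's theorem gives $|W|_{0;Q_1}\le C$. This proves the case $m=0$ and completes the proof of Theorem 1. ∎

## Appendix. Data given only inside the layers

This appendix is not used above. We show that (1.3) holds whenever $\|F\|_{m;Q_R}<\infty$, even if $F\notin X^m$.

Fix $k$ with $1\le k<L$ and put $h=\varphi_{k+1}-\varphi_k$. Let $Z$ be the set where $h$ and all its derivatives up to order $m+1$ vanish.

*The function $F|_{\Omega_k}$ has a $C^{m,\gamma}$ extension near each point $x$ with $x'\notin Z$.* If $h(x')>0$, the layer is locally bounded by at most one graph, so we flatten it and use (Ext). The same applies to $\Omega_0$ and $\Omega_L$ at every point.

If $h(x')=0$, then $\partial_e^jh(x')\ne0$ for some unit vector $e$ and some $j\le m+1$. By Rolle's theorem, a segment near $x'$ with direction near $\pm e$ contains at most $j$ zeros of $h$. Any two base points near $x'$ are joined by two such segments, of total length comparable to their distance. Lifting these as in §3.3(b), we join points of $\Omega_k$ near $x$ by paths of comparable length that stay in $\Omega_k$ except at finitely many points. The derivatives of $F$ up to order $m$ are uniformly continuous on $\Omega_k$, so Taylor's formula still holds along these paths. Whitney's theorem gives the extension. We need no bound on its norm.

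*Approximation.* Take smooth cutoffs $0\le\chi_s\le1$ with $|D^j\chi_s|\le C_js^{-j}$, equal to $0$ within distance $s$ of $Z$ and to $1$ beyond distance $4s$. Taylor's formula gives $|D^jh|\le C\operatorname{dist}(\cdot,Z)^{m+1+\gamma-j}$ for $j\le m+1$. So $|D(\chi_sh)|_{m;Q_R'}\le C$ uniformly in $s$.

For each $k$, insert the additional graph $\varphi_k+\chi_sh$, and replace $F$ by $0$ between this graph and $\varphi_{k+1}$. For the refined layers, the resulting data $F^s$ belong to $X^m$ and satisfy $\|F^s\|_{m;Q_R}\le\|F\|_{m;Q_R}$. So the solutions $u^s\in u+H^1_0(Q_R)$ with data $F^s$ satisfy (1.3) uniformly in $s$.

Since $F^s\to F$ in $L^2$, we have $u^s\to u$ in $H^1$. Each compact subset of $\Omega_k$ lies in a single refined layer for small $s$. Hence (1.3) passes to the limit by the Arzelà–Ascoli theorem. ∎
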